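\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}

\title[The Yomdin--Gromov lemma with $O(d^n)$ charts]{The optimal degree bound in the Yomdin--Gromov lemma via balanced embeddings}
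\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The algebraic lemma of Yomdin and Gromov bounds the number $\kappa_r(X)$ of $C^r$-charts needed to cover a semi-algebraic set $X\subset[-1,1]^n$ in terms of its degree $d$. This number was known to be polynomial in $d$, with an unspecified exponent. We prove that
$$
\kappa_r(X)\le C(n,r)\,d^n .
$$
The estimate holds {\it in every dimension and with no assumption on $X$}. It is optimal up to the constant, because $X$ may have on the order of $d^n$ connected components. For sets of degree $d_i$ in the $i$-th variable we obtain $C(n,r)D\log(2D)$ charts, where $D=d_1\cdots d_n$. The proof never eliminates a variable from the equations of $X$. It uses projective embeddings adapted to a measure, in which a variety of large degree looks locally like one of bounded degree.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

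We begin with the notion of a $C^r$-parametrization, which goes back to \cite{Y87,Gr87}. Put $I=[-1,1]$. For $r\ge1$ and a $C^r$ map $\psi$ from a cube in $\R^m$ to a Euclidean space, put
$$
\|\psi\|_r=\max_{1\le|\alpha|\le r}\sup|\partial^\alpha\psi| .
$$

\begin{defin}[$C^r$-charts]\label{def:chart}
Let $X\subset\R^n$ be a bounded semi-algebraic set of dimension $m$. A $C^r$-chart of $X$ is a semi-algebraic $C^r$ map $\psi:(0,1)^m\to X$ with $\|\psi\|_r\le1$. We denote by $\kappa_r(X)$ the least number of $C^r$-charts whose images cover $X$.
\end{defin}

A {\it sign set} of nonzero real polynomials $P_1,\dots,P_k$ is the set of all points where they take prescribed signs in $\{-,0,+\}$. Suppose that $X$ is a union of such sign sets. We say that $X$ has {\it degree} at most $d$ if $\sum_j\deg P_j\le d$, and {\it multidegree} at most $(d_1,\dots,d_n)$ if $\sum_j\deg_{x_i}P_j\le d_i$ for each $i$. The numbers $d$ and $d_i$ are always positive integers.

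The algebraic lemma of Yomdin and Gromov says that for $X\subset I^n$ the number $\kappa_r(X)$ is bounded in terms of $n$, $r$ and $d$ alone. Detailed proofs are in \cite{PW06,Bu08,BN21}. The lemma underlies both Yomdin's proof of the entropy conjecture for $C^\infty$ maps and the Pila--Wilkie counting theorem. See \cite{Y15} for a survey.

Much of the later work concerns the size of the bound. Cluckers, Pila and Wilkie \cite{CPW} obtained polynomial growth in $r$, see also \cite{VH}. Cluckers, Friedland and Yomdin \cite{CFY} covered $X$, outside the $\delta$-neighborhood of a set of smaller dimension, by $C(\log1/\delta)^m$ analytic charts, where $C$ is an unspecified function of the complexity of $X$. Polynomial growth in the degree is due to Binyamini and Novikov \cite{BN19}. With the derivatives normalized by $\alpha!$, their theory of complex cells gives
\be\label{eq:BN}
\mathrm{poly}_n(d)\cdot r^m
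\ee
charts. Bounds that are polynomial in the degree have since been proved for Pfaffian sets and in sharply o-minimal structures \cite{BJST,NZ,Ca26}.

These results do not identify the exponent of $d$. There is a natural candidate. Let $p$ be a monic polynomial of degree $2\lfloor d/2n\rfloor$ whose roots are simple and lie in $I$. The conditions $p(x_i)\le0$ for $i\le m$ and $p(x_i)=0$ for $i>m$ define an $m$-dimensional set with at least $\lfloor d/2n\rfloor^n$ components, and each component needs its own chart. So the best bound one can hope for is
\be\label{eq:hope}
\kappa_r(X)\le C(n,r)\,d^n,
\ee
which is the order of the Oleinik--Petrovsky--Thom--Milnor bound for Betti numbers.

The obstacle to \eqref{eq:hope} is that the known constructions are cylindrical. They remove one variable at a time by passing to discriminants and resultants, and each such step roughly squares the degree. We are not aware of a published bound even of the form $d^{O(n)}$. In this paper we prove \eqref{eq:hope}.

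\begin{thm}[Optimal degree bound]\label{thm:main}
Let $X\subset I^n$ be a semi-algebraic set of degree at most $d$. Then
$$
\kappa_r(X)\le Cd^n,
$$
where $C$ depends only on $n$ and $r$. If $X$ is compact and has $b_0(X)$ connected components, then moreover
$$
b_0(X)\le \kappa_r(X)\le b_0(X)+Cd^{\,n-1/r}\log(2d).
$$
\end{thm}

The second result allows a different degree in each variable, at the cost of one logarithm.

\begin{thm}[Multidegree bound]\label{thm:multi}
Let $X\subset I^n$ be a semi-algebraic set of multidegree at most $(d_1,\dots,d_n)$, and put $D=d_1\cdots d_n$. Then
$$
\kappa_r(X)\le CD\log(2D),
$$
where $C$ depends only on $n$ and $r$.
\end{thm}

Applied to a graph, Theorem \ref{thm:multi} gives the form of the algebraic lemma that is used in dynamics. The dimension of the target does not enter the exponent.

\begin{cor}[Polynomial maps]
Let $X\subset I^n$ have degree at most $d$, and let $f:\R^n\to\R^k$ be a polynomial map of degree at most $d$. Then $X\cap f^{-1}(I^k)$ is covered by at most $C(n,k,r)\,d^n\log(2d)$ of its $C^r$-charts $\psi$, each with $\|f\circ\psi\|_r\le1$.
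\end{cor}

In Section \ref{sec:thms} we reduce both theorems to finding one chart that carries a large part of a given measure. In Section \ref{sec:cov} we show that, near a definite fraction of any measure, a variety is a branched covering of bounded degree over a ball. In Section \ref{sec:det} we show that a branch of such a covering is determined to high accuracy by a finite jet, and we complete the proof by induction on $\dim X$.

Several ingredients are borrowed. Adapting polynomials to a measure is the principle behind polynomial partitioning \cite{GK}. The normalization we use is the balanced, or radially isotropic, position of \cite{BLY,Ba,Fo}. The passage from a volume bound to a proper projection follows the Weierstrass polydiscs of \cite{BN17}. Linear programming duality is combined with $\eps$-nets as in \cite{AK}, and the approximation of a real set by a variety of critical points is as in \cite{BPR,BB}.

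\section{Proof of Theorems \ref{thm:main} and \ref{thm:multi}}\label{sec:thms}

We first fix some notation. Given $\mathbf d=(d_1,\dots,d_n)$, put $D=d_1\cdots d_n$, and let $\cP_k$ be the space of complex polynomials of degree at most $kd_i$ in each $x_i$. For a positive integer $\lambda$, a set $X$ is {\it of class $\lambda$} if it lies in $[-\lambda,\lambda]^n$ and has multidegree at most $\lambda\mathbf d$. Unless stated otherwise, $C$ denotes positive constants that depend only on $n,r,\lambda$ and may change from line to line. They never depend on $\mathbf d$.

It is convenient to use closed or half-open cubes as domains. This is harmless. Composing with a fixed polynomial surjection from $(0,1)$ onto $[0,1]$ or $(0,1]$ in each variable multiplies $\|\psi\|_r$ by at most a constant. A constant factor in $\|\psi\|_r$ is removed by covering the domain with a bounded number of smaller cubes.

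We say that a continuous map $\psi:[0,1]^m\to\R^n$ has {\it algebraic degree} at most $\beta$ if each component satisfies an identity $A(t,\psi_i(t))=0$ with $A\ne0$ and $\deg A\le\beta$. By cylindrical decomposition in a fixed number of variables \cite{BPR}, the graph and the image of $\psi$ are then semi-algebraic of degree at most $(2\beta)^C$. Conversely, if the graph lies in an $m$-dimensional semi-algebraic set of degree at most $\beta$, then $\psi$ has algebraic degree at most $(2\beta)^C$. Normalizing the polynomials $A$ and using the Arzel\`a--Ascoli theorem, we get the following.

\medskip
\noindent{\bf Compactness.} {\it A uniformly bounded sequence of maps with $\|\psi\|_{r+1}\le C$ and algebraic degree at most $\beta$ has a subsequence converging in $C^r$ to a map of algebraic degree at most $\beta$.}
\medskip

The main work of the paper is the proof of the next statement.

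\begin{prp}[One heavy chart]\label{prp:heavy}
Let $0\le m\le n$, let $X\subset\R^n$ be of class $\lambda$ with $\dim X\le m$, and let $\nu$ be a finitely supported probability measure on $X$. There is a $C^r$ map $\psi:[0,1]^m\to X$ with $\|\psi\|_r\le1$ and algebraic degree at most $(2D)^C$ such that
$$
\nu(\im\psi)\ge\frac1{CD}.
$$
\end{prp}

We also need the cellular form of the algebraic lemma, due to Binyamini and Novikov \cite{BN21} (see also \cite[Theorem 1.9]{NZ}). No bound on the number of maps is used.

\begin{thm}[Cellular parametrization, \cite{BN21}]\label{thm:cell}
Let $Y\subset\R^a$ be bounded and semi-algebraic, and let $r\ge1$. Then $Y$ is the union of the images of finitely many semi-algebraic $C^r$ maps $\varphi$ with $\|\varphi\|_r<\infty$ of the following kind. The domain of $\varphi$ is a product of $a$ factors, each equal to $(0,1)$ or to a point. The component $\varphi_i$ depends only on the first $i$ variables and is strictly increasing in the $i$-th.
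\end{thm}

We postpone the proof of Proposition \ref{prp:heavy} to Section \ref{sec:heavy} and deduce the two theorems from it now. Taking $\nu$ uniform, with one atom in each component, we first recover the bound $b_0(X)\le CD$. This settles the case $m=0$, so let $m\ge1$.

\subsection{Proof of Theorem \ref{thm:multi} for compact sets}\label{sec:net}

Let $X$ be compact and of class $\lambda$, with $\dim X\le m$, and let $E\subset X$ be finite. Consider the maps $\psi:[0,1]^m\to X$ that satisfy the bounds of Proposition \ref{prp:heavy} with $r+1$ in place of $r$. Their images cut out finitely many subsets of $E$. By the proposition and the minimax theorem, there is a probability distribution on finitely many of these maps such that each $x\in E$ lies in $\im\psi$ with probability at least $\eps=1/(CD)$.

Draw $N\ge8/\eps$ maps independently from this distribution. By the double sampling inequality for $\eps$-nets \cite{HW}, they fail to cover $E$ with probability at most
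$$
2\,\pi(2N)\,2^{-\eps N/2}.
$$
Here $\pi(2N)$ is the largest number of subfamilies of the form $\{\psi: x\in\im\psi\}$ in a family of $2N$ of our maps. The images are subsets of $\R^n$ of degree at most $(2D)^C$, so cylindrical decomposition gives $\pi(2N)\le(2ND)^C$. Hence $E$ is covered by $N\le CD\log(2D)$ maps, where $N$ does not depend on $E$.

Now let $E$ increase to a dense subset of $X$, and pass to a limit by compactness. We obtain $N$ maps $\psi:[0,1]^m\to X$ with $\|\psi\|_r\le1$ and algebraic degree at most $(2D)^C$. The union of their images is closed and dense in $X$, so it is $X$. \qed

\subsection{Proof of Theorem \ref{thm:main} for compact sets}\label{sec:merge}

We shall see that the charts can be made small at no cost, and that many small charts can be merged into one.

Let $X\subset I^n$ be compact, of degree at most $d$, with $\dim X\le m$. Let $X^+\subset I^{3n}$ be the graph over $X$ of the $n$ complex-valued functions
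$$
\exp(2\sqrt{-1}\,d\arctan x_i)=(1+\sqrt{-1}\,x_i)^{2d}/(1+x_i^2)^d .
$$
It is compact and of bounded class with respect to $(d,\dots,d,1,\dots,1)$. By Section \ref{sec:net}, it is covered by $Cd^n\log(2d)$ maps with $\|\cdot\|_r\le1$. Along each of them the derivatives of $d\arctan x_i$ of orders $1,\dots,r$ are bounded. After projecting to $X$ and subdividing, we have therefore covered $X$ by $N\le Cd^n\log(2d)$ maps $\psi:[0,1]^m\to X$ with
$$
\|\psi\|_r\le\eps/d,
$$
where $\eps=\eps(n,r)>0$ is a constant as small as we wish.

Join two of these maps by an edge if their images meet. The resulting graph has $b_0(X)$ components, and a component with $N'$ vertices has a walk with at most $2N'$ terms that visits all of them. Put $k=\lfloor d^{1/r}\rfloor$. Cutting the walks, we cover all vertices by at most $b_0(X)+2N/k$ walks with at most $k$ terms each.

Let $\psi_1,\dots,\psi_{k'}$ be such a walk. Choose $a_i,b_i\in[0,1]^m$ with $\psi_i(b_i)=\psi_{i+1}(a_{i+1})$. Fix a semi-algebraic $C^r$ partition of unity $\chi_0,\chi_1,\chi_2$ on $[0,1]$ with $\chi_0=1$ near $0$, $\chi_1=1$ on $[\frac13,\frac23]$ and $\chi_2=1$ near $1$. Fix also a semi-algebraic $C^r$ map $\chi:[0,1]\to[0,1]$ taking $[\frac13,\frac23]$ onto $[0,1]$. The map
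$$
\omega_i(t)=\chi_0(t_m)a_i+\chi_1(t_m)\big(t_1,\dots,t_{m-1},\chi(t_m)\big)+\chi_2(t_m)b_i
$$
takes the cube onto itself. It equals $a_i$ near $t_m=0$ and $b_i$ near $t_m=1$. So the maps $\psi_i\circ\omega_i$ can be concatenated in the variable $t_m$. After rescaling this variable we get one $C^r$ map on $[0,1]^m$, with image $\bigcup_i\im\psi_i$ and with
$$
\|\cdot\|_r\le C(n,r)\,k^r\eps/d\le C(n,r)\,\eps .
$$
For small $\eps$ this proves the second assertion of the theorem. The first follows for compact $X$, since $b_0(X)\le Cd^n$. Note that the degrees of the graphs of our maps are bounded in terms of $n,r,d$. \qed

\subsection{Sets that are not closed}

An arbitrary set consists of a compact part and a thin collar. The collar is handled by the following lemma.

\begin{lem}\label{lem:collar}
Let $\phi:(0,\tau_0)\times[0,1]^k\to I^n$ be semi-algebraic. Suppose that each $\phi(\tau,\cdot)$ is $C^{r+1}$, with $\|\phi(\tau,\cdot)\|_{r+1}\le1$. Then there is an integer $q\ge1$ such that, for all small $\tau_1>0$, the map $(w,t)\mapsto\phi(\tau_1w^q,t)$ is $C^r$ on $(0,1]\times[0,1]^k$ and has $\|\cdot\|_r\le1$.
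\end{lem}

\begin{proof}
Here the constants $C'$ may depend on $\phi$. Apply Theorem \ref{thm:cell}, with $r+1$, to the graph of $(\tau,t)\mapsto(\partial_t^\alpha\phi)_{|\alpha|\le r}$. The part of this graph where $\tau$ is small is covered by those maps $\varphi$ for which $\varphi_1(0^+)=0$. By Puiseux's theorem there is $q$ such that all the corresponding functions $\varphi_1^{-1}(w^q)$ are analytic at $w=0$. Substitute this function for the first variable of $\varphi$, and freeze the other variables.

We find $w^*>0$ with the following property. For each $(w_0,t_0)$ in the box $(0,w^*]\times[0,1]^k$ there is a curve $g:(0,w^*]\to[0,1]^k$ with $g(w_0)=t_0$ such that $g(w)$ and all $(\partial_t^\alpha\phi)(w^q,g(w))$, $|\alpha|\le r$, have $\|\cdot\|_{r+1}\le C'$. Taylor's formula in $t$ gives
$$
\Big|\phi(w^q,t)-\sum_{|\alpha|\le r}(\partial_t^\alpha\phi)(w^q,g(w))\frac{(t-g(w))^\alpha}{\alpha!}\Big|\le C'|t-g(w)|^{r+1}.
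$$
The sum has $\|\cdot\|_{r+1}\le C'$ as a function of $(w,t)$. Hence its Taylor polynomial of degree $r$ at $(w_0,t_0)$ approximates $\phi(w^q,t)$ on the box within $C'|(w,t)-(w_0,t_0)|^{r+1}$. The constant is uniform in $(w_0,t_0)$. By the converse of Taylor's theorem, $\phi(w^q,t)$ is $C^r$ on the box, with bounded derivatives.

Finally replace $w$ by $\tau_1^{1/q}w$. This makes every derivative that involves $w$ as small as we like, and the other derivatives are bounded by hypothesis.
\end{proof}

Let $X\subset I^n$ be any union of sign sets of $P_1,\dots,P_k$, of dimension $m\ge1$. Let $\mu(x)$ be the least nonzero value among the $|P_j(x)|$, or $+\infty$ if there is none. For $\tau>0$ put
$$
X_\tau=\{x\in X:\mu(x)\ge\tau\},\qquad Y_\tau=\{x\in X:\mu(x)=\tau\}.
$$
Both sets are compact, and both are unions of sign sets of the $P_j$ and $P_j\pm\tau$. For small $\tau$ we have $\dim Y_\tau\le m-1$. If $Y_\tau$ is empty for all small $\tau$, then $X$ is compact. Otherwise $Y_\tau$ is nonempty for all small $\tau$.

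Let $N$ stand for $Cd^n$ in the case of Theorem \ref{thm:main}, and for $CD\log(2D)$ in the case of Theorem \ref{thm:multi}. By the compact case, $Y_\tau$ is covered by $N$ maps $\phi_i(\tau,\cdot):[0,1]^{m-1}\to Y_\tau$ with $\|\cdot\|_{r+1}\le1$, whose graphs have degree bounded independently of $\tau$. By definable choice we may take the $\phi_i$ semi-algebraic in $(\tau,t)$. For small $\tau_1$, Lemma \ref{lem:collar} gives $N$ maps into $X$ that cover $\bigcup_{0<\tau\le\tau_1}Y_\tau$. The rest of $X$ lies in the compact set $X_{\tau_1}$, which needs another $N$ maps. This completes the deduction of Theorems \ref{thm:main} and \ref{thm:multi}. \qed

\section{Branched coverings adapted to a measure}\label{sec:cov}

In this section $1\le m\le n$, and $V\subset\C^n$ is the common zero set of real polynomials $Q_1,\dots,Q_{n-m}\in\cP_\lambda$. We assume that they are {\it general}, that is, they lie in a nonempty Zariski open set on which the following facts hold. By Bertini's theorem, the $Q_i$ cut out transversally a smooth irreducible $m$-dimensional subvariety of $(\mathbb P^1)^n$, in which $V$ is dense. The ring $\bigoplus_k\cP_k$ is Cohen--Macaulay, so the $Q_i$ form a regular sequence in it and generate a prime ideal. Therefore, for $k\ge n\lambda$,
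$$
H(k):=\dim\cP_k|_V=\sum_{a=0}^{n-m}(-1)^a\binom{n-m}{a}\prod_{i=1}^n\big((k-a\lambda)d_i+1\big).
$$
This is an iterated difference of $\prod_i(kd_i+1)$. The latter polynomial has coefficients in $[0,2^nD]$ and leading coefficient $D$. Hence, with $k_0=n\lambda+1$,
\be\label{eq:hilb}
H(k_0)\ge D,\qquad H(k)-H(k-1)\le CDk^{m-1}\quad(k\ge k_0).
\ee

We write $B_t$ for the open Euclidean ball of radius $t$ about $0$ in a complex vector space, and $\e$ for the last basis vector of $\R^m$.

\begin{prp}[Adapted coverings]\label{prp:cov}
There are constants $\ell,K_0,C_0\ge1$, depending only on $n$ and $\lambda$, with the following property. Let $G\in\cP_\lambda$ be real and not identically zero on $V$. Let $\nu$ be a Borel probability measure on $V\cap[-\lambda,\lambda]^n$ that gives no mass to proper subvarieties of $V$.

Then there are real rational functions $u=(u_1,\dots,u_m)$ and $s$, with numerators and a common denominator $q_0$ in $\cP_C$, and a set $\Sigma$ with $\nu(\Sigma)\ge1/C$, as follows. Each $p\in\Sigma$ has $|u(p)|<1$ and belongs to a conjugation invariant set $U$, open and closed in $V\cap\{q_0\ne0,\ |u|<8\}$, such that:
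\begin{enumerate}
\item The map $u:U\to B_8$ is proper and finite, of degree at most $\ell$. On $U$ we have $|x_i|\le C_0$ and $|s|\le1$.
\item At the points of $U$ where $s\ne0$, the map $u$ is a local biholomorphism and $G\neq0$.
\item Each subinterval of $[-1,1]$ of length $\eta\le\frac12$ contains a point $w$ such that $|s|\ge\eta^{K_0}$ at all points of $U$ over $u(p)+w\e$.
\end{enumerate}
\end{prp}

We take $\ell$ and $K_0$ to be integers. The proof embeds $V$ in a space whose dimension grows with $D$, so it needs estimates that do not depend on the ambient dimension.

\subsection{Random projections}

Let $Y$ be a closed complex submanifold of pure dimension $m$ in a domain of $\C^N$, and let $q\in Y$. As long as the ball $B(q,t)$ lies in the domain, the ratio $t^{-2m}\vol(Y\cap B(q,t))$ is nondecreasing in $t$, and
\be\label{eq:mean}
|f(q)|^2\le C(m)\,t^{-2m}\int_{Y\cap B(q,t)}|f|^2
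\ee
for every holomorphic $f$ on $Y$. These are the monotonicity formula and the mean value inequality for minimal submanifolds \cite{Si}. They are independent of $N$.

\begin{lem}\label{lem:proj}
Given $m$ and $A$, there are positive constants $\rho,c,C$ as follows. Let $Y$ be a closed complex submanifold of pure dimension $m$ of $B_{1/2}\subset\C^N$, with $0\in Y$ and $\vol Y\le A$. Let $g_0,\dots,g_m$ be affine functions whose coefficients are independent real standard Gaussians, and put $u=(g_1,\dots,g_m)/(\rho g_0)$.

With probability at least $c$ we have $|u(0)|<1$, and the component $U$ of $0$ in $Y\cap\{g_0\ne0,\ |u|<9\}$ has these properties: it lies in $B_{1/8}$, we have $|g_0-1|\le\frac1{100}$ on it, the map $u:U\to B_9$ is proper, and $\int_U|\det du|^4\le C$.
\end{lem}

\begin{proof}
All constants in this proof depend only on $m$ and $A$. Put $Y'=Y\cap\bar B_{1/4}$. By \eqref{eq:mean} with $f=1$, for $\eps\le\frac14$ the set $Y'$ has an $\eps$-net of at most $C\eps^{-2m}$ points. Let $\Pi_\eps$ be the orthogonal projection onto the complex span of their real and imaginary parts. It is a real projection of rank at most $C\eps^{-2m}$, and $|z-\Pi_\eps z|\le\eps$ on $Y'$. Put $\Pi=\Pi_{1/16}$.

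We claim that there are a constant $\rho\in(0,\frac1{10})$, a number $t\in(0,\frac1{16})$, and a real linear map $L:\im\Pi\to\C^m$ of norm at most $1$, such that
\be\label{eq:L}
|L\Pi z|\ge10\rho\qquad\text{for all } z\in Y'\text{ with }|\Pi z|=t .
\ee
Only $\rho$ is required to be independent of $Y$. The projection $\Pi$ maps $Y'\cap\{|\Pi z|<\frac18\}$ properly to the ball $B_{1/8}$ of $\im\Pi$, a space of bounded dimension. The image is an analytic set of pure dimension $m$ that contains $0$ and has volume at most $A$. Suppose that \eqref{eq:L} fails for all $L$ and $t$ along a sequence of such sets, with $\rho\to0$. By Bishop's compactness theorem \cite{Ch}, a subsequence converges to an analytic set $Z$ of dimension $m$. Real linear maps are Zariski dense among complex ones. So some real $L$ has a kernel meeting the tangent cone of $Z$ at $0$ only in $0$. For small $t$ this $L$ has no zero on $Z\cap\{|z|=t\}$, a contradiction. The claim follows.

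The set $\Omega=Y'\cap\{|\Pi z|<t\}$ is a neighborhood of $0$ in $Y$ with closure in $B_{1/8}$, and \eqref{eq:L} applies on its boundary. Let $\Pi'$ be the projection onto $\im\Pi+\im\Pi_\eps$. Write $g=(g_0,\dots,g_m)$ as a sum of two independent terms,
$$
g(z)=g(\Pi'z)+g''(z).
$$
On $Y'$ we have $\E|g''(z)|^2\le(m+1)\eps^2$. So \eqref{eq:mean} gives $\E\sup_\Omega|g''|^2\le C\eps^2$. Fix $\eps$ so small that $\sup_\Omega|g''|\le\rho/20$ with probability at least $\frac12$. The first term is a standard Gaussian vector in a space of bounded dimension. With probability bounded below, it is within $\rho/20$ of $(1,L\Pi)$ on the unit ball.

Thus $|g-(1,L\Pi)|\le\rho/10$ on $\bar\Omega$ with probability at least $2c$, for a constant $c>0$. In that event $|u(0)|<1$ and $|u|>9$ on $\partial\Omega$. Hence $U\subset\Omega$, and $u:U\to B_9$ is proper. Moreover $|\det du|\le C|dg|^m$ on $U$, where $dg$ is restricted to the tangent space of $Y$. At each point $\E|dg|^{4m}\le C$. By Markov's inequality, $\int_Y|dg|^{4m}\le C$ outside an event of probability $c$.
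\end{proof}

\subsection{Proof of Proposition \ref{prp:cov}}

The conditions on $p$ and on the random choices that occur below are semi-algebraic or are bounds on integrals, so they define Borel sets. For a nonzero vector $\xi$ we write $\hat\xi=\xi/|\xi|$.

\medskip
\noindent{\it Step 1. A balanced embedding.}
Let $\xi=(\xi_1,\dots,\xi_N)$ be a real basis of $\cP_{k_0}|_V$. By \eqref{eq:hilb}, $N\ge D$. The vector $\xi(x)$ never vanishes, since $1\in\cP_{k_0}$. We can choose the basis so that
\be\label{eq:iso}
\int\hat\xi\,\hat\xi^*\,d\nu=\Id/N .
\ee
We recall the argument. Hyperplanes have measure zero. By compactness there is then $\eps>0$ with $\nu\{|\langle\hat\xi,y\rangle|<\eps\}\le1/(2N)$ for all real unit vectors $y$. A matrix $S\in SL_N(\R)$ has least singular value at least $\|S\|^{1-N}$. Taking for $y$ its top singular vector, we get
$$
\int\log|S\hat\xi|\,d\nu\ge\log\eps+\tfrac12\log\|S\|.
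$$
So the integral attains its minimum on $SL_N(\R)$. The vanishing of its derivative there is \eqref{eq:iso} for the basis $S\xi$.

Put $C_0=10n\lambda$ and
$$
v(x)=\xi(x)\otimes(1,x/C_0)\in\cH:=\C^N\otimes\C^{n+1}.
$$
Since $\hat v\hat v^*\le\hat\xi\hat\xi^*\otimes\Id$, we have
\be\label{eq:frame}
\int\hat v\,\hat v^*\,d\nu\le\Id/D .
\ee
The components of $v$ lie in $\cP_{k_0+1}$, and $v$ embeds $V$ in $\mathbb P(\cH)$. By the multihomogeneous B\'ezout theorem the image has degree at most $CD$. Hence its Fubini--Study volume is at most $CD$.

For $p$ in the support of $\nu$ let $a_p=\hat v(p)$, a real unit vector, and put
$$
\zeta_p(q)=\frac{v(q)}{\langle v(q),a_p\rangle}-a_p\in a_p^\perp,\qquad V_p=\{q\in V:|\zeta_p(q)|<\tfrac12\}.
$$
If $q\in V_p$, then $|\langle\hat v(q),a_p\rangle|^2>\frac45$. The angle between the lines through $(1,q/C_0)$ and $(1,0)$ is then less than $\arctan\frac12+\arctan\frac1{10}<\frac\pi4$, so $|q|<C_0$. Thus $\zeta_p$ identifies $V_p$ with a closed submanifold of $B_{1/2}\subset a_p^\perp$. We give $V_p$ the induced Euclidean metric. It agrees with the Fubini--Study metric up to an absolute factor.

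By \eqref{eq:frame}, $\nu\{p:q\in V_p\}\le5/(4D)$ for every $q\in V$. Integrating over $q$ gives $\int\vol V_p\,d\nu(p)\le C$. Hence $\vol V_p\le C$ for all $p$ in a set of measure at least $\frac12$.

\medskip
\noindent{\it Step 2. The map $u$.}
Let $g_0,\dots,g_m$ be independent real standard Gaussian linear forms on $\cH$. On each affine hyperplane $a_p+a_p^\perp$ they restrict to affine functions as in Lemma \ref{lem:proj}. By Fubini's theorem, one choice of these forms satisfies the conclusion of the lemma for all $p$ in a set $\Sigma_1$ with $\nu(\Sigma_1)\ge1/C$, on which $\vol V_p\le C$. Fix this choice, and put
$$
v_0=g_0\circ v,\qquad u_i=(g_i\circ v)/(\rho v_0).
$$
For $p\in\Sigma_1$ let $U_p\subset V_p$ be the set given by the lemma. It is relatively compact in $V_p$, so it is the component of $p$ in $V\cap\{v_0\ne0,\ |u|<9\}$. In particular it is conjugation invariant. The fibers of $u:U_p\to B_9$ are compact analytic subsets of $\C^n$, so they are finite. The degree equals $\int_{U_p}|\det du|^2/\vol B_9$, which is at most a constant $\ell$.

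\medskip
\noindent{\it Step 3. Equations of the bad hypersurface.}
Let $J=v_0^{2m}\det\partial(Q,u)/\partial x\in\cP_C$. It is not identically zero on $V$, because $u$ is finite on the sets $U_p$. Put $Z=V\cap\{GJ=0\}$. We need a polynomial that vanishes on $Z$ and has comparable size on all sheets of $U_p$. The product $GJ$ itself need not have this property.

Let $k$ be a large integer. Until $k$ is fixed, the constants $C$ do not depend on it. Put $\phi(q)=\hat v(q)^{\otimes k}$. Let $\cT\subset\cH^{\otimes k}$ be the span of $\phi(Z)$, and let $P_\cT$ be the orthogonal projection onto $\cT$. Multiplication by $GJ$ is injective on $\C[V]$, so \eqref{eq:hilb} gives
\be\label{eq:T}
\dim\cT\le\dim\cP_{k(k_0+1)}|_Z\le CDk^{m-1}.
\ee

For $p\in\Sigma_1$ consider the operator $A_p=\int_{U_p}\phi\,\phi^*$. On $U_p$ we have
$$
|\langle\phi(q),\phi(q')\rangle|\le\exp\big(-k|\zeta_p(q)-\zeta_p(q')|^2/4\big).
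$$
By monotonicity, a ball of radius $t$ centered in $U_p$ meets $U_p$ in volume at most $Ct^{2m}$. Schur's test for the kernel $\langle\phi(q),\phi(q')\rangle$ therefore gives
\be\label{eq:Ap}
\|A_p\|\le Ck^{-m}.
\ee

Let $S_p$ be the sum of the $k$ commuting projections that act as $a_pa_p^*$ in one tensor factor and as the identity in the others. Let $\Pi_p$ be the spectral projection of $S_p$ for the eigenvalues that are at least $k/2$. Then $\Pi_p\le\frac2kS_p$, so by \eqref{eq:frame}
\be\label{eq:Pip}
\int\Pi_p\,d\nu(p)\le2\,\Id/D .
\ee
For $q\in U_p$, the spectral measure of $S_p$ at the unit vector $\phi(q)$ is binomial, with $k$ trials and success probability more than $\frac45$. By Chebyshev's inequality, $|\phi(q)-\Pi_p\phi(q)|^2\le3/k$. Using \eqref{eq:Ap} we get
$$
\int_{U_p}|P_\cT\phi|^2\le2\tr(P_\cT\Pi_pA_p\Pi_p)+\frac Ck\le\frac C{k^m}\tr(P_\cT\Pi_p)+\frac Ck .
$$
Integrating in $p$, and using \eqref{eq:T} and \eqref{eq:Pip}, we obtain
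$$
\int_{\Sigma_1}\Big(\int_{U_p}|P_\cT\phi|^2\Big)d\nu(p)\le\frac Ck .
$$

Hence, for $p$ in a set $\Sigma_2\subset\Sigma_1$ with $\nu(\Sigma_2)\ge\nu(\Sigma_1)/2$, the set $E_p=\{q\in U_p:|P_\cT\phi(q)|^2>\frac12\}$ has volume at most $C/k$. By the Cauchy--Schwarz inequality and the bound on $\int|\det du|^4$, its image $u(E_p)$ has measure at most $Ck^{-1/2}$. Fix $k=k(n,\lambda)$ so that this is less than $\vol B_1$. For each $p\in\Sigma_2$ there is then a point $b_p\in B_1\setminus u(E_p)$.

\medskip
\noindent{\it Step 4. The function $s$.}
The space $\cT$ is conjugation invariant. Let $\gamma$ be a standard Gaussian vector in the real part of $\cT^\perp$, and put
$$
q_0=v_0^k,\qquad s=\langle v^{\otimes k},\gamma\rangle/q_0 .
$$
The numerator is a real polynomial in $\cP_C$ that vanishes on $Z$. This gives (2).

Let $p\in\Sigma_2$. On $U_p$ we have $\frac12\le|v|/|v_0|\le2$. So $\E|s|^2\le C$ on $U_p$, and $\E|s|^2\ge1/C$ at each of the at most $\ell$ points over $b_p$. At such a point, the real or the imaginary part of $s$ is a Gaussian of variance at least $1/C$. Therefore, with probability at least $\frac12$,
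$$
\int_{U_p}|s|^2|\det du|^2\le C\qquad\text{and}\qquad|s|\ge1/C\ \text{ on }U_p\cap u^{-1}(b_p).
$$
Fix $\gamma$ so that this holds on a set $\Sigma_3\subset\Sigma_2$ with $\nu(\Sigma_3)\ge\nu(\Sigma_2)/2$. The sum of $|s|^2$ over the fibers of $u|_{U_p}$, with multiplicities, is plurisubharmonic on $B_9$ and has bounded integral. So $|s|\le C$ on $U:=U_p\cap u^{-1}(B_8)$. Dividing $s$ by this constant gives (1).

For $p\in\Sigma_3$ let $\cN(z)$ be the product of the values of $s$ on $U\cap u^{-1}(z)$, with multiplicities. It is holomorphic on $B_8$, with $|\cN|\le1$ and $\max_{\bar B_1}|\cN|\ge1/C$. The pairs $(\cN,z)$, with $\cN$ any such function and $z\in\bar B_1$, form a compact space. For each pair there is a real unit vector $y$ with $\cN(z+wy)\not\equiv0$ as a function of $w$. By compactness, $y$ can be chosen from a fixed finite set so that $\max_{|w|\le1}|\cN(z+wy)|\ge1/C$. Take $z=u(p)$. Pass to a set $\Sigma\subset\Sigma_3$ of measure at least $1/C$ on which $y$ is constant, and apply a real orthogonal map to $u$ so that $y=\e$.

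By Jensen's formula, $\cN(u(p)+w\e)$ has at most $C$ zeros $w_i$ in $|w|\le2$. By Harnack's inequality, its modulus is at least $C^{-1}\prod_i|w-w_i|$ for $|w|\le1$. An interval of length $\eta\le\frac12$ contains a point at distance at least $\eta/C$ from all the $w_i$. At that point $|\cN|\ge\eta^{K_0}$, for a suitable constant $K_0$. Every factor of $\cN$ has modulus at most $1$, so (3) follows. \qed

\section{Finite determinacy and the proof of Proposition \ref{prp:heavy}}\label{sec:det}

The coverings of Proposition \ref{prp:cov} have bounded degree, but we have no control over their iterated discriminants. We shall instead join each point to a hypersurface of $V$ by a lifted segment, and read off all that happens along the segment from a jet at its endpoint. Differentiating a bounded number of times multiplies degrees only by a constant. This is what keeps the exponent from growing in the induction.

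\subsection{Continuing a branch from its jet}

Fix $m,n,\ell,K_0$.

\begin{defin}[Pointed coverings]
A pointed covering consists of a complex manifold $U$ of dimension $m$, a proper finite holomorphic map $u:U\to B_8$ of degree at most $\ell$, holomorphic functions $f_0,\dots,f_n$ on $U$ with $|f_i|\le1$, and a point $c\in U^*:=\{f_0\ne0\}$ with $|u(c)|\le2$. We require $u$ to be a local biholomorphism on $U^*$.

We denote by $\sigma(\eta)$ the lift to $U^*$, starting at $c$, of the path $u(c)+\eta\e$, $0\le\eta\le1$, as far as it exists. The $M$-jet of the covering is the tuple $j=(j_0,\dots,j_n)$ of the Taylor polynomials of degree $M$ of the functions $f_i\circ\sigma$ at $0$.
\end{defin}

The {\it characteristic polynomial} of $f_i$ is $\prod_{u(q)=z}(T-f_i(q))$, with multiplicities, multiplied by a power of $T$ so as to have degree $\ell$. Its coefficients are holomorphic in $z\in B_8$ and bounded by $2^\ell$.

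\begin{lem}\label{lem:radius}
If $q\in U^*$ and $|u(q)|\le3$, then $u$ has a holomorphic inverse through $q$, with values in $U^*$, on the ball of radius $|f_0(q)|^\ell/C(m,\ell)$ about $u(q)$.
\end{lem}

\begin{proof}
Let $F(z,T)$ be the characteristic polynomial of $f_0$. Let $U'$ be the component of $q$ in the preimage of the ball of radius $\delta\le1$ about $u(q)$. On $U'$ we have $|F(u(q),f_0)|\le C\delta$. So the connected set $f_0(U')$ lies in a union of $\ell$ discs of radius $(C\delta)^{1/\ell}$. If $2\ell(C\delta)^{1/\ell}<|f_0(q)|$, then $U'\subset U^*$. In that case $U'$ is a connected unramified covering of a ball, so it has one sheet.
\end{proof}

\begin{prp}[Finite determinacy]\label{prp:det}
For every integer $R>K_0$ there are $M$, a number $h_0\in(0,\frac14)$, a semi-algebraic set $\cG$ of pairs $(j,h)$ with $0<h\le h_0$, and a bounded semi-algebraic map $\Xi:\cG\to\C^n$, with the following properties. For every pointed covering with $M$-jet $j$, and every $h\in(0,h_0]$:
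\begin{enumerate}
\item[(a)] If $\sigma$ exists on $[0,h]$ and $|f_0(\sigma(\eta))|\ge\eta^{K_0}$ there, then $(j,h)\in\cG$.
\item[(b)] If $(j,h)\in\cG$, then $\sigma$ exists on $[0,h]$, we have $|f_0(\sigma(h))|\ge h^{K_0}/4$, and $|f_i(\sigma(h))-\Xi_i(j,h)|\le h^R$ for $i=1,\dots,n$.
\end{enumerate}
\end{prp}

This is not a consequence of Taylor's formula, since the radius of convergence of $f_i\circ\sigma$ at $0$ may be arbitrarily small compared with $h$. For the proof put
$$
K=\ell K_0+2,\qquad L=\ell^2,\qquad\Lambda=9KL,\qquad M=2\ell R\Lambda^L .
$$
We take $h_0$ small in terms of these numbers and $m$. Let $\Delta_\eta$ be the disc $|w-\eta|\le\eta^K$, and let $|\cdot|_\eta$ be the supremum norm on it.

\begin{defin}[Tracks]
A polynomial $F(w,T)$ is admissible if it is monic of degree $\ell$ in $T$, has degree at most $M$ in $w$, and its coefficient of $w^aT^b$ has modulus at most $2^{\ell-a}$ for all $a,b$.

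A track on $(0,h]$ for a polynomial $j_i$ is a continuous family $y_\eta$, $0<\eta\le h$, of complex polynomials of degree at most $M$ such that, for some admissible $F$ and some $\eta_*>0$,
\be\label{eq:track}
|F(w,y_\eta(w))|_\eta<\eta^M\ \text{ for all }\eta,\qquad|y_\eta-j_i|_\eta<\eta^M\ \text{ for }\eta\le\eta_* .
\ee
\end{defin}

For $|w|\le1$ the roots of an admissible polynomial have modulus at most $2^{\ell+2}$. For $w\in\Delta_\eta$, the value $y_\eta(w)$ is within $\eta^{M/\ell}$ of a root of $F(w,\cdot)$.

\begin{lem}\label{lem:unique}
Two tracks $y,y'$ on $(0,h]$ for the same polynomial, with $h\le h_0$, satisfy $|y_\eta-y'_\eta|_\eta\le\eta^R$ for all $\eta\le h$.
\end{lem}

\begin{proof}
Let $F,F'$ be the corresponding admissible polynomials. Let $\beta_1(w)\ge\dots\ge\beta_L(w)$ be the distances from a root of $F(w,\cdot)$ to a root of $F'(w,\cdot)$, divided by $2^{\ell+3}$. The product $\beta_1\cdots\beta_i$ is the largest modulus of a root of a monic polynomial with holomorphic coefficients. So $V_i=\log(\beta_1\cdots\beta_i)$ is subharmonic or identically $-\infty$. On the unit disc we have
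\be\label{eq:Vi}
L\log\beta_i\le V_i\le\log\beta_i\le0 .
\ee
The maximum of $V_i$ on $|w|\le t$ is convex in $\log t$ and nonpositive at $t=1$. It follows that
$$
\mu_i(\eta)=\frac{\max_{|w|\le2\eta}V_i(w)}{\log(2\eta)}\in[0,\infty]
$$
is a nondecreasing function of $\eta$.

Define $\gamma=\gamma(\eta)\in(-\infty,\infty]$ by $|y_\eta-y'_\eta|_\eta=\eta^\gamma$. We claim that if $1\le\gamma\le M/(2\ell)$, then
\be\label{eq:claim}
\gamma/(2K)\le\mu_i(\eta)\le4L\gamma\qquad\text{for some }i .
\ee
By Bernstein's inequality, $|y_\eta-y'_\eta|\ge\eta^\gamma/2$ on a disc $\Delta'\subset\Delta_\eta$ of radius $\eta^{K+1}$. At each $w\in\Delta'$ this modulus is within $2\eta^{M/\ell}\le2\eta^{2\gamma}$ of one of the numbers $2^{\ell+3}\beta_i(w)$. So there is an index $i(w)$ with
$$
\eta^{2\gamma}\le\beta_{i(w)}(w)\le\eta^\gamma .
$$
Let $i$ be the largest index that occurs. Then $\beta_i\ge\eta^{2\gamma}$ at some point of $\Delta'$, and \eqref{eq:Vi} gives the upper bound in \eqref{eq:claim}. Also $\beta_i\le\eta^\gamma$, and hence $V_i\le\gamma\log\eta$, on all of $\Delta'$. Apply the three circles theorem about the center of $\Delta'$, with radii $\eta^{K+1}$, $4\eta$ and $\frac12$. It gives
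$$
\max_{|w|\le2\eta}V_i\le\gamma\log\eta\cdot\frac{\log(8\eta)}{\log(2\eta^{K+1})}\le\frac{\gamma\log\eta}{2K},
$$
which implies the lower bound in \eqref{eq:claim}.

The function $\gamma$ is continuous, and for small $\eta$ it is at least $M-1\ge R\Lambda^L$ by \eqref{eq:track}. Suppose that it takes a value below $R$. Then there are $\eta_0<\dots<\eta_L$ with $\gamma(\eta_a)=R\Lambda^{L-a}$. Two of them, say $\eta_a<\eta_b$, satisfy \eqref{eq:claim} with the same $i$. Thus
$$
\gamma(\eta_a)/(2K)\le\mu_i(\eta_a)\le\mu_i(\eta_b)\le4L\gamma(\eta_b).
$$
This gives $\Lambda\le8KL$, a contradiction.
\end{proof}

The next lemma shows that the existence of a track is a semi-algebraic condition.

\begin{lem}\label{lem:section}
Let $O$ be a relatively open semi-algebraic subset of $(0,h]\times\R^b$ that contains the graph $\Gamma$ of a continuous map on $(0,h]$. Then $O$ contains the graph of a continuous semi-algebraic map on $(0,h]$, of degree bounded in terms of $b$ and the degree of $O$.
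\end{lem}

\begin{proof}
Take a cylindrical decomposition of $O$, with the time $\eta\in(0,h]$ as first coordinate. A cell over an interval is identified with the product of that interval and an open cube, by a homeomorphism of bounded degree that preserves $\eta$. So two of its points at different times are joined by a section of bounded degree inside the cell.

Start in a cell that $\Gamma$ meets at arbitrarily small times, and follow a section with constant cube coordinates from time $0$ to a point of $\Gamma$. Suppose that we have reached a point of $\Gamma$ in a cell $O'$. Let $\eta'$ be the supremum of the times at which $\Gamma$ is in $O'$. Choose a convex neighborhood in $O$ of the point of $\Gamma$ at time $\eta'$. Move forward inside $O'$, if necessary, to a point of $\Gamma$ in this neighborhood. Then move along a segment to a point of $\Gamma$ in the neighborhood at a time greater than $\eta'$, or at time $h$ if $\eta'=h$. No cell is used twice, so we reach time $h$ in a bounded number of steps.
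\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:det}]
Let $\cG$ be the set of pairs $(j,h)$ for which there are tracks $y^0,\dots,y^n$ on $(0,h]$ for $j_0,\dots,j_n$, with
\be\label{eq:G}
|y^0_\eta(\eta)|>\eta^{K_0}/2\qquad\text{for all }\eta\le h .
\ee
Once $j$, $h$, $\eta_*$ and the admissible polynomials are fixed, conditions \eqref{eq:track} and \eqref{eq:G} define a relatively open set of bounded degree in the variables $(\eta,y^0,\dots,y^n)$. By Lemma \ref{lem:section} we may restrict to semi-algebraic tracks of bounded degree. Hence $\cG$ is semi-algebraic, and the tracks can be chosen to depend semi-algebraically on $(j,h)\in\cG$. Put $\Xi_i(j,h)=y^i_h(h)$. These values are bounded, since they are close to roots of admissible polynomials.

Suppose that $\sigma$ exists on $[0,h']$, where $h'\le h_0$, and that
\be\label{eq:low}
|f_0(\sigma(\eta))|\ge\eta^{K_0}/4\qquad\text{for }\eta\le h' .
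\ee
By Lemma \ref{lem:radius}, the germ of $f_i\circ\sigma$ at $\eta\in(0,h']$ extends holomorphically, bounded by $1$, to the disc of radius $\eta^{K-1}$ about $\eta$. Its Taylor polynomial of degree $M$ at $\eta$ therefore differs from it by at most $2\eta^{M+1}$ on $\Delta_\eta$. These Taylor polynomials form a track for $j_i$, which we call the true track. Indeed, restrict the characteristic polynomial of $f_i$ to the disc $u(c)+w\e$, $|w|\le2$, and truncate it at degree $M$ in $w$. The result $F$ is admissible by Cauchy's estimates. The first quantity in \eqref{eq:track} is at most $C(\ell,M)\eta^{M+1}$, and the second is $O(\eta^{M+1})$ as $\eta\to0$.

Part (a) follows by taking the true tracks. For (b), let $h'$ be the supremum of the times in $[0,h]$ up to which $\sigma$ exists and satisfies \eqref{eq:low}. Then $h'>0$, and by Lemma \ref{lem:radius} the lift $\sigma$ extends a little beyond $h'$. Apply Lemma \ref{lem:unique} to the true tracks and the chosen tracks on $(0,h']$. It gives $|f_i(\sigma(h'))-y^i_{h'}(h')|\le(h')^R$ for all $i$. Since $R>K_0$ and $h_0<\frac14$, it follows from \eqref{eq:G} that \eqref{eq:low} is strict at $h'$. Hence $h'=h$, and (b) is proved.
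\end{proof}

\subsection{Proof of Proposition \ref{prp:heavy}}\label{sec:heavy}

We use induction on $m$, for all $n,r,\lambda$ and $\mathbf d$ at once. Let $X$ be a union of sign sets of polynomials $P_j$ with $\prod_jP_j\in\cP_\lambda$.

\medskip
\noindent{\it Step 1. Thickening.}
Choose $\tau>0$ smaller than all nonzero values of the $|P_j|$ at the atoms of $\nu$. Let $0<\delta<\tau$. To each atom $p$ attach the set of $x\in(-\lambda-1,\lambda+1)^n$ such that
$$
|P_j(x)|<\delta\ \text{ if }P_j(p)=0,\qquad\operatorname{sign}(P_j(p))\,P_j(x)>\tau\ \text{ otherwise}.
$$
Let $\Omega_\delta$ be the union of these open sets. Put $\lambda'=4\lambda+2$ and
$$
G=\prod_j(P_j^2-\delta^2)(P_j^2-\tau^2)\prod_i\big((\lambda+1)^2-x_i^2\big)\in\cP_{\lambda'} .
$$
Then $\Omega_\delta$ is open and closed in $\R^n\setminus\{G=0\}$. Every limit of points of $\Omega_\delta$, as $\delta\to0$, lies in the sign set of an atom, and hence in $X$. By compactness and subdivision it is enough to prove the following, with constants independent of $\delta$.

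\begin{itemize}
\item[($*$)] There is a map $\psi:[0,1]^m\to\Omega_\delta$, with $\|\psi\|_{r+1}\le C$ and algebraic degree at most $(2D)^C$, that passes within $\delta$ of atoms of total mass at least $1/(CD)$.
\end{itemize}

\noindent{\it Step 2. Reduction to a general complete intersection.}
All displacements of atoms in this step are so small that the atoms stay distinct, stay in $\Omega_\delta$, and move by less than $\delta$ in total.

Move each atom inside its sign set to a point $p$ near which that set is a manifold. Some $m$ of the coordinates restrict to an immersion on this manifold at $p$. Keeping atoms of total mass at least $2^{-n}$, we may assume that these are always $x_1,\dots,x_m$. Then $p$ is an isolated point of its sign set on the plane $\{x_1=p_1,\dots,x_m=p_m\}$.

If $m=n$, put $V=\C^n$. Otherwise let $P_\eps=\prod_j(P_j^2+\eps^2)$, and suppose that $a$ of the $P_j$ vanish at $p$. Then $P_\eps(p)=O(\eps^{2a})$ as $\eps\to0$. On a fixed small sphere about $p$ in the plane above, $P_\eps$ is bounded below by a positive multiple of $\eps^{2a-2}$. So for small $\eps$, and then for small $b$, the restriction of $P_\eps-\sum_{i>m}b_ix_i$ to the plane has a local minimum near $p$. By Sard's theorem we can choose $b$ so that these minima are nondegenerate for all atoms. Thus the equations
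$$
\partial P_\eps/\partial x_i=b_i,\qquad i=m+1,\dots,n,
$$
have a real solution near each atom, at which their differentials are independent. This persists under small real perturbations. So we may replace them by general real equations $Q_1=\dots=Q_{n-m}=0$ from $\cP_{\lambda'}$. Let $V$ be their complex zero set.

If $m=0$, the multihomogeneous B\'ezout theorem shows that we have kept at most $CD$ atoms, and a constant map proves ($*$). This starts the induction.

Let $m\ge1$. Spread the mass of each atom over a small nearby piece of the real manifold $V\cap\Omega_\delta$, proportionally to its Riemannian volume, and normalize. Since $V$ is irreducible, the resulting measure gives no mass to proper subvarieties. Apply Proposition \ref{prp:cov} to it, with $\lambda'$ and $G$. We obtain $\ell,K_0,C_0$ and $u,s,q_0,\Sigma$. Put
$$
f_0=s,\qquad f_i=x_i/C_0,\qquad K_1=\ell K_0(r+2),\qquad R=(r+1)K_1 .
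$$
Let $M,h_0,\cG,\Xi$ be given by Proposition \ref{prp:det}. They depend only on $n,m,r,\lambda$.

\medskip
\noindent{\it Step 3. Sliding to a hypersurface.}
Let $J=\det\partial(Q,u)/\partial x$, and define a rational vector field on $V$ by
$$
\partial g=J^{-1}\det\partial(Q,u_1,\dots,u_{m-1},g)/\partial x .
$$
It is the lift of $\e$ under $u$. For a set $U$ of Proposition \ref{prp:cov}, every $c\in U^*$ with $|u(c)|\le2$ defines a pointed covering. Write $\sigma_c$ for its lift and $j(c)$ for its $M$-jet. The coefficients of $j(c)$ are the values $\partial^af_i(c)/a!$ for $a\le M$. They are rational functions of $c$ that do not depend on $U$. Their numerators and denominators lie in $\cP_C$, and the denominators can be taken nonzero wherever $q_0\ne0$ and $J\ne0$.

Put
$$
g_1=\partial s\cdot\prod_{a\in\mathbb Z,\ |a|\le2/h_0}(u_m-ah_0),
$$
omitting the factor $\partial s$ if it vanishes identically on $V$. Remove from $\Sigma$ the null set where $sg_1=0$. From each of the small pieces that still meets $\Sigma$ choose one point of $\Sigma$, and give it the mass of the corresponding atom. We get a finite set of mass at least $1/C$. Keeping half of this mass, and replacing $u_m$ by $-u_m$ if necessary, we obtain a finite set $\Sigma'$ on which $s\,\partial s\ge0$.

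Choose $\tau'>0$ smaller than all values of $|s|$ on $\Sigma'$, and put
$$
W=\{x\in V:q_0\ne0,\ g_1\cdot(s^2-\tau'^2)=0\}.
$$
It is disjoint from $\Sigma'$, so $\dim W\le m-1$.

For $p\in\Sigma'$, lift the path $u(p)-t\e$, $t\ge0$, starting at $p$, until it first meets $W$. Until then $|s|>\tau'$, so the lift exists by Lemma \ref{lem:radius}. It is real, by uniqueness of lifts. Because of the factors $u_m-ah_0$, it meets $W$ at a time $h_p\in(0,h_0]$. Let $c_p\in U^*$ be its endpoint. Then $|u(c_p)|\le2$ and
$$
p=\sigma_{c_p}(h_p).
$$
Neither $s$ nor $\partial s$ changes sign along the way, so $|s(\sigma_{c_p}(\eta))|$ is nondecreasing on $[0,h_p]$. Property (3) of Proposition \ref{prp:cov}, for the interval $[-h_p,\eta-h_p]$, now gives $|s(\sigma_{c_p}(\eta))|\ge\eta^{K_0}$. By Proposition \ref{prp:det}(a),
$$
(j(c_p),h_p)\in\cG .
$$

\noindent{\it Step 4. The induction.}
Identify the space of jets with an open cube by a semi-algebraic homeomorphism. Apply Theorem \ref{thm:cell}, with $r+2$, to the graph of $\Xi$, with the jet coordinates first and $h$ next. This graph is a fixed set, so the number of maps and their norms are constants.

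The jet part of each cellular map is an injective map on an open cube $(0,1)^b$. Let $A$ be its image and $\theta:A\to(0,1)^b$ its inverse. Since the image of the cellular map lies in a graph, the remaining components depend on at most one further variable $w$. So this image is
$$
\big\{\big(j,\Phi_0(\theta(j),w),\Phi_1(\theta(j),w)\big):j\in A,\ w\in(0,1)\big\},
$$
where $\Phi_0$ gives $h$, $\Phi_1$ gives $\Xi$, and both have $\|\cdot\|_{r+2}\le C$. Keeping mass at least $1/C$, we may assume that one cellular map serves all $p\in\Sigma'$. That is, $j(c_p)\in A$ and $h_p=\Phi_0(\theta(j(c_p)),w_p)$ for some $w_p$. Restrict $w$ to a compact interval that contains all the $w_p$, and rescale this interval to $[0,1]$.

Let $X^+\subset\R^{n+m+b}$ be the set of points $\big(c,u(c),\theta(j(c))\big)$, where
$$
c\in W\cap[-C_0,C_0]^n,\qquad s(c)J(c)\ne0,\qquad|u(c)|\le2,\qquad j(c)\in A .
$$
Its dimension is at most $m-1$. To describe it, we substitute $j(c)$ into the fixed polynomials that define the graph of $\theta$, and clear denominators. Hence $X^+$ is of class $C$ with respect to $(d_1,\dots,d_n,1,\dots,1)$, {\it and the product of these degrees is still $D$}.

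Move the mass of each $p\in\Sigma'$ to the point of $X^+$ over $c_p$. The induction hypothesis, with $r+2$, gives a map
$$
[0,1]^{m-1}\to X^+,\qquad t\mapsto\big(c(t),u(c(t)),\vartheta(t)\big),
$$
with $\|\cdot\|_{r+2}\le1$ and algebraic degree at most $(2D)^C$. The map $c(t)$ passes through $c_p$ for all $p$ in a set $\Sigma''\subset\Sigma'$ of mass at least $1/(CD)$.

The points $c(t)$, together with the lifted paths from $c_p$ to $p$ for $p\in\Sigma''$, form a connected subset of $V\cap\{q_0\ne0,\ |u|<8\}$. So they lie in a single set $U$. Put $h(t,w)=\Phi_0(\vartheta(t),w)$. Then $(j(c(t)),h(t,w))\in\cG$ for all $(t,w)\in[0,1]^m$. By Proposition \ref{prp:det}(b) we can define
$$
\psi(t,w)=\sigma_{c(t)}(h(t,w))\in U^*\subset\C^n,
$$
and we have
\be\label{eq:approx}
|s\circ\psi|\ge h^{K_0}/4,\qquad|\psi/C_0-\Phi_1(\vartheta,w)|\le Ch^R .
\ee

Lifts under a local homeomorphism depend continuously on the path and on the initial point, so $\psi$ is continuous. It is real, it avoids $\{G=0\}$, and its image contains $\Sigma''$. Therefore its image lies in $\Omega_\delta$. Moreover
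\be\label{eq:upsi}
u(\psi(t,w))=u(c(t))+h(t,w)\e .
\ee
For given $(t,w)$, this equation has finitely many solutions in $V\cap\{q_0\ne0,\ J\ne0\}$. So the graph of $\psi$ lies in an $m$-dimensional set of degree at most $(2D)^C$, and $\psi$ has algebraic degree at most $(2D)^C$.

\medskip
\noindent{\it Step 5. The derivatives of $\psi$.}
The right side of \eqref{eq:upsi} has $\|\cdot\|_{r+2}\le C$. Locally, $\psi$ is its composition with an inverse branch of $u$. By Lemma \ref{lem:radius} and \eqref{eq:approx}, this branch is holomorphic and bounded on a ball of radius $h^{\ell K_0}/C$. By Cauchy's estimates, $\psi$ is $C^{r+2}$, and its derivatives up to that order are at most $Ch^{-K_1}$.

Put $E=\psi/C_0-\Phi_1(\vartheta,w)$. The subtracted term has $\|\cdot\|_{r+2}\le C$. So $|E|\le Ch^R$, and the derivatives of $E$ of order $r+2$ are at most $Ch^{-K_1}$. Fix a point of $[0,1]^m$, and evaluate $h$ there. Since $h$ is $C$-Lipschitz, the point lies in a subcube of side $\eps=h^{K_1}/C$ on which $h$ varies by at most a factor $2$. For $|\alpha|\le r+1$, the interpolation inequality for intermediate derivatives on this subcube gives
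$$
|\partial^\alpha E|\le C\big(\eps^{-|\alpha|}h^R+\eps^{r+2-|\alpha|}h^{-K_1}\big)\le C,
$$
because $R=(r+1)K_1$. Hence $\|\psi\|_{r+1}\le C$. This proves ($*$), and with it Proposition \ref{prp:heavy}. \qed

\subsection{}
We close with what the argument does not give. The order $M$ of the jets grows with $r$, and Theorem \ref{thm:cell} is applied in the space of these jets. So our constant $C(n,r)$ is not shown to be polynomial in $r$, and in this respect \eqref{eq:BN} remains stronger. It is natural to ask whether $d^n\,\mathrm{poly}_n(r)$ charts suffice, and whether the constant in the theorem of \cite{CFY} on analytic charts can be taken of order $d^n$. Our charts may overlap and need not be injective, so they do not give a triangulation. Finally, we do not know whether the logarithm in Theorem \ref{thm:multi} is needed.

\end{document}
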